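\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\ml}{\mathcal}
\newcommand{\R}{\mathbb{R}}
\newcommand{\wt}[1]{[#1]}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\bb}{\mathrm{b}}
\newcommand{\pG}{p_{\mathrm{Gla}}}

\title{Small data blow-up above the Glassey exponent\\ for waves with and without second sound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the wave equation $\psi_{tt}-\Delta\psi=|\psi_t|^p$ and the inviscid Cattaneo-type model $(\tau\partial_t+1)(\psi_{tt}-\Delta\psi)=\partial_t|\psi_t|^p$ in $\R^n$. The Glassey conjecture predicts that small, smooth, compactly supported data generate global solutions of the first equation whenever $p>1+\frac{2}{n-1}$. We disprove it in every dimension $n\geqslant6$. For $1+\frac{2}{n-1}<p<\frac32$ and for both equations, we construct $\ml{C}_0^\infty$ data whose multiples by a sequence $\epsilon_j\to0$ all lead to blow-up. The solutions cannot be continued even as distributions with $\psi_t\in L^p_{\mathrm{loc}}$. The blow-up is caused by a beam of high frequency which the nonlinearity emits where the zero set of $\psi_t$ touches a characteristic hyperplane to high order.

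\medskip
\noindent\textbf{AMS Classification (2020)} 35L71, 35L05, 35B33, 35B44, 35A01.
\end{abstract}

\section{Introduction}
A small wave in a medium without viscosity can survive only if dispersion weakens it before the nonlinearity takes over. This competition is central in nonlinear acoustics, where Cattaneo's law of heat conduction leads to third-order equations of Jordan-Moore-Gibson-Thompson type; see the survey \cite{K}. We show that in high dimensions the decay rate of linear waves does not decide the outcome.

\subsection{Background of inviscid models with second sound}
Chen, Liu, Palmieri and Qin \cite{CLPQ} studied a Cattaneo-type model with a quadratic nonlinearity. With viscosity they obtained global small data solutions. Without viscosity they proved blow-up for $n\leqslant3$ under sign conditions, and they asked what happens in higher dimensions. For blow-up in bounded domains we refer to \cite{NW}.

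Their bound on the dimension has a familiar origin. Linear waves decay like $t^{-(n-1)/2}$, so a nonlinearity of order $p$ in the derivatives has a non-integrable effect exactly when
\[
p\leqslant\pG(n):=1+\frac{2}{n-1}.
\]
For $p=2$ this means $n\leqslant3$. The same exponent governs the blow-up result of Chen and Palmieri \cite{CP} for the Moore-Gibson-Thompson equation. The general question behind these results is whether $\pG(n)$ is the true threshold. We study it for the power-law version of the inviscid model,
\begin{equation}\label{C}
(\tau\partial_t+1)(\psi_{tt}-\Delta\psi)=\partial_t|\psi_t|^p,\qquad(\psi,\psi_t,\psi_{tt})|_{t=0}=(\psi_0,\psi_1,\psi_2),
\end{equation}
with $\tau>0$, and for the classical equation which describes its high frequencies,
\begin{equation}\label{W}
\psi_{tt}-\Delta\psi=|\psi_t|^p,\qquad(\psi,\psi_t)|_{t=0}=(\psi_0,\psi_1).
\end{equation}

\subsection{Background of the Glassey conjecture}
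Glassey \cite{G} conjectured that $\pG(n)$ is the critical exponent of \eqref{W}. In particular, for $p>\pG(n)$ all sufficiently small multiples of given $\ml{C}_0^\infty$ data should produce global solutions.

Blow-up for $1<p\leqslant\pG(n)$ is known in all dimensions by the work of John, Schaeffer, Rammaha, Agemi and Zhou \cite{J,Sc,Ra,A,Z}. Global existence for $p>\pG(n)$ was proved by Sideris \cite{Si} for radial data in $\R^3$, and by Hidano and Tsutaya \cite{HT} and Tzvetkov \cite{T} for general data when $n=2,3$. Hidano, Wang and Yokoyama \cite{HWY} proved it for radial data in all dimensions $n\geqslant3$ when $\pG(n)<p<1+\frac2{n-2}$. To our knowledge, the conjecture has remained open for non-radial data in high dimensions.

Two known phenomena are related to our construction. Rough data concentrated along a light ray can destroy local solvability, as was shown by Lindblad \cite{L} and by Liu and Wang \cite{LW}. A power nonlinearity limits the regularity of a solution at its zeros, even if the data are smooth; see Cazenave, Dickstein and Weissler \cite{CDW} and Pineau and Taylor \cite{PT}.

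\subsection{Main purpose of the paper}
We show that the second phenomenon can produce the concentration required by the first, at a late time. Our purposes are
\begin{enumerate}
\item to prove that \eqref{C} and \eqref{W} blow up for arbitrarily small smooth data with fixed compact support, when $n\geqslant6$ and $\pG(n)<p<3/2$;
\item to deduce that the Glassey conjecture, in its classical formulation, is false for all $n\geqslant6$.
\end{enumerate}
Section \ref{S2} states the results and explains the mechanism. Section \ref{S3} contains the linear tools and the starting approximation. In Section \ref{S4} we construct the solution ahead of the emitted front, and in Section \ref{S5} we prove that it cannot be continued.

\subsection{Notations}
We put $m:=(n-1)/2$, $F(v):=|v|^p$ and $\jt:=1+|t|$, and $B_R$ is the ball of radius $R$ about the origin. We write
\[
x=(x_1,y),\quad y=(y',y'')\in\R^3\times\R^{n-4},\quad\bar x=(x_1,y')\in\R^4,\quad\theta=t-x_1,\quad s=t+x_1,
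\]
and likewise $z=(z_1,z',z'')$ and $\bar z=(z_1,z')$. Thus $\Box=\partial_t^2-\Delta=4\partial_s\partial_\theta-\Delta_y$. The retarded inverse of $\Box$ is $\Box^{-1}$. A \emph{past set} contains, with each point, its backward light cone down to the initial time.

The constants in $\lesssim$, $\gtrsim$ and $\simeq$ may depend on the fixed parameters, on the number of derivatives and on the iteration index $j$. They never depend on the parameters $\varepsilon$ and $\Lambda$ introduced below. The exponents $c,C>0$ in powers of $\Lambda$ do not depend on $j$.

\section{Main results}\label{S2}
\subsection{Blow-up above the Glassey exponent}
We use a deliberately weak notion of solution.

\begin{defn}\label{D1}
Let the data be smooth. A \emph{local solution} of \eqref{C} or \eqref{W} is a $\ml{C}^\infty$ solution in a cone $\{t\geqslant0,\ |x-x_0|\leqslant T-t\}$ which attains the data on its base. A \emph{global solution} is a function $\psi\in L^1_{\mathrm{loc}}((0,\infty)\times\R^n)$ with $\psi_t\in L^p_{\mathrm{loc}}$ which satisfies the equation in the sense of distributions and agrees with every local solution.
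\end{defn}

The last requirement only asks that classical solutions be respected where they exist. By the energy inequality in cones, it holds automatically for solutions of the Cauchy problem with locally finite energy and $\psi_t\in L^{p-1}_{t,\mathrm{loc}}L^\infty_{x,\mathrm{loc}}$.

\begin{theorem}\label{T1}
Let $n\geqslant6$ and $\pG(n)<p<3/2$, and consider either \eqref{C} or \eqref{W}. For all $R_0>0$, $N\in\mathbb{N}$ and $\epsilon>0$ there are data in $\ml{C}_0^\infty(B_{R_0})$, with $\ml{C}^N$ norm less than $\epsilon$, for which no global solution exists. The same holds for all smooth data which coincide with them on $\{x_1\geqslant-R_0\}$.
\end{theorem}

\begin{theorem}\label{T2}
Under the same assumptions, let $\{\epsilon_j\}$ be any sequence of positive numbers. There are data in $\ml{C}_0^\infty(\R^n)$ such that, for every $j$, the problem with $\epsilon_j$ times these data has no global solution. In particular, the Glassey conjecture is false for every $n\geqslant6$.
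\end{theorem}

\begin{remark}
For $n\geqslant6$ we have $1+\frac2{n-2}\leqslant\frac32$. Hence radial symmetry cannot be removed from the global existence theorem of \cite{HWY} for any exponent in its range. Moreover, the blow-up range contains $(1,3/2)$ for \eqref{W} in every dimension, although $\pG(n)\to1$ as $n\to\infty$.
\end{remark}

\subsection{Philosophy of the proof}
Suppose that $\psi_t$ has size $\varepsilon$ and vanishes simply on a piece of the hyperplane $\theta=0$. Then $|\psi_t|^p$ contains the term $\varepsilon^p|\theta|^p$, which emits a flat front carrying all frequencies. We make the emitting piece narrow in the three directions $y'$ and wider in $y''$. For a long time the front then spreads as in $\R^4$. At distance $\sigma$ ahead of it, the field is positive and of size roughly
\[
\varepsilon^p\,t^{-3/2}\sigma^{p-3/2}.
\]
Since $p<3/2$, this is large for small $\sigma$. Since $p<\pG(4)$, a thin layer blows up before it can spread in $y''$.

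By finite speed of propagation, only the region ahead of this layer has to be controlled. We arrange that $\psi_t$ is positive on the interior of its support there, so that the nonlinearity acts as a smooth function.

To treat both equations together, let $\gamma=0$ and $u=\psi$ for \eqref{W}, and let $\gamma=1/\tau$ and $u=\tau^{-1/(p-1)}\psi$ for \eqref{C}. Then \eqref{C} becomes $(\partial_t+\gamma)\Box u=\partial_tF(u_t)$. Set
\[
\ml{M}f(t):=f(t)-\gamma\int_{-\infty}^t\mathrm{e}^{-\gamma(t-t')}f(t')\,\mathrm{d}t',\qquad\ml{L}:=\partial_t\Box^{-1}\ml{M}.
\]
As $(\partial_t+\gamma)\ml{M}=\partial_t$, in both cases it suffices to solve $\Box u=\ml{M}F(u_t)$.

From now on $m(p-1)>1$ and $p<3/2$. We fix an integer $k$ so large that
\begin{equation}\label{par}
\beta:=\frac1{2k}\leqslant\min\Big\{\frac18,\frac1m,\frac{p-1}2\Big\},\qquad a:=\frac32-p-\frac{13}4\beta>0,
\end{equation}
and we put $\mu:=\frac32(p-1)<\frac34$ and $\kappa:=\beta/8$. The order of contact is described by
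\[
\varphi(s,y):=s^{8k}+|y'|^{2k}+|y''|^{8k}.
\]
The \emph{weight} $\wt\alpha$ of a derivative $\partial^\alpha$ in $(\theta,s,y)$ is obtained by counting $1$ for each $\partial_\theta$, $\beta$ for each $\partial_{y'}$, and $\beta/4$ for each $\partial_s$ or $\partial_{y''}$.

\section{Linear estimates and the starting approximation}\label{S3}
\subsection{Positive majorants}
The fundamental solution of $\Box$ is not positive for $n\geqslant4$, but it is a time derivative of a positive kernel. Let $G_\lambda$ be the Green function of $\lambda^2-\Delta$, so that
\begin{equation}\label{Green}
G_\lambda(x)\simeq|x|^{2-n}(1+\lambda|x|)^{m-1}\mathrm{e}^{-\lambda|x|}.
\end{equation}
Let $\ml{P}(t,x):=c_n|x|^{2-n}(t^2-|x|^2)^{m-1}\mathbf{1}_{\{t>|x|\}}$. For a suitable $c_n>0$, the integral representation of the Bessel function $K_{n/2-1}$ gives $\int\mathrm{e}^{-\lambda t}\ml{P}\,\mathrm{d}t=\lambda^{2-n}G_\lambda$. Therefore
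\begin{equation}\label{P}
\Box^{-1}f=\ml{P}*\partial_t^{n-2}f,\qquad\ml{P}*(\mathrm{e}^{\lambda t}g(x))=\lambda^{2-n}\mathrm{e}^{\lambda t}G_\lambda*g.
\end{equation}
A \emph{majorant} is a sequence of functions
\[
W_l(t,x)=\int\lambda^l\mathrm{e}^{\lambda t}(G_\lambda*g_\lambda)(x)\,\mathrm{d}\nu(\lambda),\qquad l=0,1,2,\dots,
\]
where $g_\lambda\geqslant0$ and $\nu$ is a positive measure on $[1,\infty)$. H\"older's inequality gives
\begin{equation}\label{logc}
W_lW_{l'}\leqslant W_0W_{l+l'}.
\end{equation}

\begin{lemma}\label{L1}
For $0\leqslant h\in L^1(\R)$ we have $\ml{P}*(h(t)W_{l+n-1})\lesssim\|h\|_{L^1}W_l$. Consequently, if a smooth function $f$ vanishes near the initial time and $|\partial_t^{l+n-1}f|\leqslant hW_{l+n-1}$ on a past set, then $|\partial_t^l\ml{L}f|\lesssim\|h\|_{L^1}W_l$ there.
\end{lemma}
\begin{proof}
Let $\Phi(r)\lesssim(1+r)^{-m}\mathrm{e}^r$ be the mean of $\mathrm{e}^{r\omega_1}$ over $\mathbb{S}^{n-1}$, as in \cite{YZ}. The mean of $G_\lambda(x-\cdot)$ over the sphere $|z|=r$ equals $\Phi(\lambda\min\{r,|x|\})G_\lambda(\max\{r,|x|\})$, which is at most $\Phi(\lambda r)G_\lambda(x)$. Hence $g=G_\lambda*g_\lambda$ satisfies, for $t'>0$,
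\[
\ml{P}(t',\cdot)*g\lesssim g\int_0^{t'}r(t'^2-r^2)^{m-1}\Phi(\lambda r)\,\mathrm{d}r\lesssim\lambda^{1-n}\mathrm{e}^{\lambda t'}g.
\]
Multiplying by $\lambda^{l+n-1}\mathrm{e}^{\lambda(t-t')}h(t-t')$ and integrating gives the first claim. Since $W_l$ increases in $t$, the operator $\ml{M}$ only replaces $h$ by a function with at most twice its $L^1$ norm. The second claim now follows from \eqref{P}.
\end{proof}

\subsection{A positive background}
\begin{lemma}\label{L2}
There is $R>0$, independent of $\gamma$, with the following property. For small $\varepsilon>0$ there is a smooth solution $u^\bb$ of $\Box u^\bb=\ml{M}F(u_t^\bb)$ in $\{t\geqslant-1,\ \theta\leqslant1\}$ which vanishes for $|x+Re_1|\geqslant t+R+1$ and satisfies
\[
|\partial^\alpha u^\bb|\lesssim\varepsilon\jt^{-m}\ \text{ for all }\alpha,\qquad v^\bb:=u_t^\bb\gtrsim\varepsilon\jt^{-m}\ \text{ for }|x|\leqslant t+\tfrac34.
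\]
\end{lemma}
\begin{proof}
In this proof $r=|x+Re_1|$, $\xi=t-r+R+1$ and $\eta=t+r$. The region in question lies in $\{\xi\leqslant2,\ r\geqslant R-2\}$. Let $E(\xi)=\mathrm{e}^{-1/\xi}$, and let $\chi_0$ be a smooth function equal to $0$ for $r\leqslant R-3$ and to $1$ for $r\geqslant R-2$. We take $u^\bb=r^{-m}U$, where $U=0$ for $\xi\leqslant0$ and, for $0<\xi\leqslant2$ and $\eta\in\R$,
\[
U=\int_0^\xi\Big(\varepsilon E+\frac14\int_{-\infty}^\eta N[U]\,\mathrm{d}\eta'\Big)\mathrm{d}\xi',\qquad N[U]=\chi_0(r)\Big(\frac{\ml{M}|U_t|^p}{r^{m(p-1)}}-\frac{m(m-1)}{r^2}U\Big).
\]
Let $E_l(\xi)=\sup_{0<\xi'\leqslant\xi}\xi'^{-2l}E(\xi')\simeq\xi^{-2l}E(\xi)$, and let $\|U\|_l$ be the supremum of $|\partial^\alpha_{\xi,\eta}U|/E_l$ over $|\alpha|=l+1$. Each $E_l$ is nondecreasing, and both powers of $r$ in $N[U]$ are integrable. So for large $R$ and small $\varepsilon$ the right-hand side maps the set
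\[
|U_\xi-\varepsilon E|+|U_\eta|\leqslant\varepsilon E/2
\]
into itself, and it contracts $\|\cdot\|_0$ with constant $C(\varepsilon^{p-1}+R^{-1})\leqslant1/2$.

On this set $U_t\simeq\varepsilon E$, so the Picard iterates are smooth. In a derivative of order $l$ of $N[U]$, the derivatives of order $l+1$ of $U$ enter linearly, with the same small constant. By induction on $l$, the other terms are $O(\varepsilon E_l)$ times an integrable power of $r$. Thus all iterates, and hence $U$, satisfy $\|U\|_l\lesssim\varepsilon$ for every $l$. Finally, $|x|\leqslant t+3/4$ implies $\xi\geqslant1/4$.
\end{proof}

\subsection{A wave with a degenerate zero}
Let $\ml{K}:=\{|x|\leqslant t+1/2\}$. Given $t_0\in(0,1/4)$, we call $D$ an \emph{admissible wave} if it is the time derivative of a free wave whose data at $t=-t_0$ belong to a bounded subset of $\ml{C}_0^\infty(B_{1/4})$. For $t\geqslant-t_0$ such a wave is supported in $\ml{K}$ and satisfies $|\partial^\alpha D|\lesssim\jt^{-m}$.

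\begin{lemma}\label{L3}
There are $t_0,c_1\in(0,1/4)$ and admissible waves $D$ and $h_\alpha$, $\wt\alpha<1$, with the following properties.
\begin{enumerate}
\item[(a)] $\partial^{\alpha'}h_\alpha(0)=\delta_{\alpha\alpha'}$ for $\wt\alpha,\wt{\alpha'}<1$.
\item[(b)] The function $v_0:=v^\bb-\varepsilon D$ satisfies $\partial^\alpha v_0(0)=0$ for $\wt\alpha<1$, and $-\partial_tv_0(0)\simeq\varepsilon$.
\item[(c)] $v_0\simeq\varepsilon\jt^{-m}\min\{1,|\theta|+\varphi\}$ in $\ml{K}\cap\{t\geqslant-t_0,\ \theta\leqslant c_1\min\{1,\varphi\}\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For small $\delta$ let $s=\delta^3S$, $\theta=\delta\Theta$, $y=\delta^2Y$ and $t_0=\delta^3$. The wave equation becomes $4\tilde u_{S\Theta}=\Delta_Y\tilde u$.

Given $g\in\ml{C}_0^\infty(\{|S|,|Y|<1\})$, there is a smooth solution $\tilde u$ in $\{\Theta\leqslant0\}$ with $\tilde u_S=g$ on $\Theta=0$, supported in the causal past of $\{\Theta\leqslant0,\ S\leqslant1,\ |Y|\leqslant1\}$. This is the usual reduction of a characteristic problem \cite{Re}. Define the $\Theta$-derivatives on $\Theta=0$ by $\tilde u_0=-\int_S^\infty g$ and $\tilde u_{i+1}=-\frac14\int_S^\infty\Delta_Y\tilde u_i$, and realize them by Borel's lemma. The error is flat at $\Theta=0$, and it is removed with the advanced fundamental solution.

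Put $D[g]:=\partial_t(\delta^3\tilde u)=\tilde u_S+\delta^2\tilde u_\Theta$. In $\{t\geqslant-t_0,\ \theta\leqslant0\}$ it is supported in the box
\[
-2\leqslant S\leqslant1,\qquad|Y|\leqslant2,\qquad-3\delta^2\leqslant\Theta\leqslant0.
\]
Fix a cut-off $\zeta_0(S,Y)$ equal to $1$ near $0$. Consider the map which sends a polynomial $q$ of degree at most $8k$ to the Taylor polynomial of that degree of $D[\zeta_0q]|_{\Theta=0}$. It differs from the identity by $O(\delta^2)$, so it is invertible. This yields the $h_\alpha$.

Choose a smooth $\Gamma(S,Y)$ which equals $\varphi(S,Y)$ near $0$, is positive elsewhere, and satisfies
\[
1-\Gamma\in\ml{C}_0^\infty(\{|S|,|Y|<1\}),\qquad\int_0^\infty\Delta_Y\Gamma(S,0)\,\mathrm{d}S>0.
\]
In the new variables, $b:=v^\bb/\varepsilon$ equals $b(0)+O(\delta)$ on the box, with all derivatives. Hence there is $q=O(\delta)$ such that, for $D:=b(0)D[1-\Gamma]+D[\zeta_0q]$,
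\[
(b-D)|_{\Theta=0}=b(0)\Gamma+O\big(\delta|(S,Y)|^{8k+1}\big).
\]
Moreover,
\[
\partial_\Theta(b-D)(0)=-\frac{b(0)}4\int_0^\infty\Delta_Y\Gamma(S,0)\,\mathrm{d}S+O(\delta).
\]
So $b-D\simeq|\Theta|+\Gamma$ on the box if $\delta$ is small. We fix such a $\delta$. We extend the Cauchy data of the finitely many free waves smoothly across $\theta=0$, which makes $D$ and the $h_\alpha$ admissible.

This proves (a) and (b). It also proves (c) for $\theta\leqslant0$, even for $|x|\leqslant t+3/4$. As $|\nabla v_0|\lesssim\varepsilon\jt^{-m}$, (c) extends to the stated range for small $c_1$.
\end{proof}

\section{Smooth solutions ahead of the front}\label{S4}
\subsection{Domains and the iteration scheme}
For a large parameter $\Lambda$ we put
\[
\sigma_1=\Lambda^{-1},\quad\sigma_2=\Lambda^{\kappa-1},\quad T_1=\Lambda^{1-\beta-\kappa},\quad T_2=\Lambda^{1-\beta},\quad\vartheta=\Lambda^{\beta-1-\kappa}.
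\]
The amplitude $\varepsilon$ is determined by
\begin{equation}\label{M}
M:=\varepsilon^p\sigma_1^{-a},\qquad M^{p-1}T_2^{1-\mu}=\log\Lambda.
\end{equation}
Since $(1-\beta)(1-\mu)>7/32$ and $p(p-1)<3/4$, we have $\Lambda^{-C}\leqslant\varepsilon\leqslant\Lambda^{-1/4}$.

Let $\Omega:=\{\omega\in\mathbb{S}^3:|\omega-e_1|\leqslant\vartheta\}$. By Young's inequality,
\begin{equation}\label{tilt}
|\omega\cdot\bar z-z_1|\leqslant\vartheta|z'|+\vartheta^2|z_1|\leqslant2\Lambda^{-\kappa}(\sigma_1+|z'|^{2k})\qquad(\omega\in\Omega,\ |z|\leqslant5).
\end{equation}
With $\theta_0:=c_1t_0^{8k}$ we introduce the past sets
\begin{align*}
\ml{D}_0&:=\{-t_0\leqslant t\leqslant-t_0/2,\ \theta\leqslant\theta_0\},\\
\ml{D}_i&:=\Big\{-t_0\leqslant t\leqslant2T_i,\ \theta\leqslant\theta_0,\ \max_{\omega\in\Omega}\omega\cdot\bar x-t\geqslant\sigma_i/2\Big\},\qquad i=1,2.
\end{align*}
Thus $\ml{D}_1$ reaches closer to the front, while $\ml{D}_2$ lasts longer.

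Let $\chi(t)$ be smooth, with $\chi=0$ near $-t_0$ and $\chi=1$ for $t\geqslant-t_0/2$. Let $P_*$ be the point $\theta=-\sigma_1$, $s=0$, $y=0$. Starting from $v_{-1}:=v^\bb$ and $v_0$, we define on $\ml{D}_0\cup\ml{D}_1\cup\ml{D}_2$, for $j\geqslant0$,
\begin{equation}\label{it}
f_j:=\chi\big(F(v_j)-F(v_{j-1})\big),\qquad e_j:=\ml{L}f_j-\sum_{\wt\alpha<1}(\partial^\alpha\ml{L}f_j)(P_*)\,h_\alpha,\qquad v_{j+1}:=v_j+e_j.
\end{equation}
The waves $h_\alpha$ adjust the data so that the degenerate zero survives. All $f_j$ and $e_j$ are supported in $\ml{K}$. Only a fixed number of steps will be used.

\subsection{Estimates near the zero}
On $\ml{D}_{\mathrm{loc}}:=(\ml{D}_0\cup\ml{D}_1)\cap\ml{K}\cap\{t\leqslant4\}$ we use the weights
\[
d:=\varphi(s,y)-\theta,\qquad\rho:=\varphi(\min\{s,0\},y)-\theta.
\]
The first measures the distance to the zero, and the second the distance to the ray issuing from it. Both are $\simeq1$ on $\ml{D}_0\cap\ml{K}$. On the rest of $\ml{D}_{\mathrm{loc}}$, \eqref{tilt} gives $\theta\leqslant-\sigma_1/4+2\Lambda^{-\kappa}|y'|^{2k}$. Hence replacing $-\theta$ by $|\theta|$ changes $d$ and $\rho$ only by bounded factors, and
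\begin{equation}\label{wts}
\sigma_1\lesssim\rho\leqslant d\lesssim1,\qquad v_0\simeq\varepsilon d\qquad\text{on }\ml{D}_{\mathrm{loc}}.
\end{equation}

We write $f=O_q(A)$ if $|\partial^\alpha f|\lesssim A(1+\rho^{q-\wt\alpha})$ on $\ml{D}_{\mathrm{loc}}$ for all $\alpha$. We write $f=O_*(A)$ if $f=O_p(A)$ and, in addition, $|\partial^\alpha f|\lesssim Ad^{1-\wt\alpha}$ for $\wt\alpha\leqslant1$.

\begin{lemma}\label{L4}
\begin{enumerate}
\item[(a)] If $f=O_p(1)$ is supported in $\ml{K}$ and vanishes near $t=-t_0$, then $\ml{L}f=O_p(1)$.
\item[(b)] If $e=O_p(1)$ and $|\partial^\alpha e(P_*)|\lesssim\sigma_1$ for $\wt\alpha<1$, then $e=O_*(1)$.
\item[(c)] If $v\simeq d$ and $v,e=O_*(1)$, then $v^{p-1}e=O_p(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The weight $\rho$ is nonincreasing in $s$ and in $\theta$. So $\ml{M}$ and the retarded integrals $\partial_s^{-1}$, $\partial_\theta^{-1}$ preserve each class $O_q$. Since $\partial_\theta\rho=-1$, the integral $\partial_\theta^{-1}$ even maps $O_q$ to $O_{q+3/4}$. Let $I=\frac14\partial_s^{-1}\partial_\theta^{-1}$. Then $\partial_tI=\frac14(\partial_s^{-1}+\partial_\theta^{-1})$ preserves $O_q$, and $\Delta_yI$ maps $O_q$ to $O_{q+1/2}$ because $2\beta\leqslant1/4$. Now use
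\[
\Box^{-1}=\sum_{i<N}I(\Delta_yI)^i+\Box^{-1}(\Delta_yI)^N.
\]
For given $\alpha$ and large $N$, the derivative $\partial^\alpha\partial_t^{n-1}(\Delta_yI)^N\ml{M}f$ is bounded. By \eqref{P}, the last term then contributes a bounded function to $\partial^\alpha\ml{L}f$.

(b) We may stay near the origin, since $d\simeq1$ elsewhere. Derivatives of weight at most $1+\beta$ are bounded, because $1+\beta\leqslant p$. Integrate along segments from $P_*$ in the plane $\theta=-\sigma_1$. Downward induction on the weight gives $|\partial^\alpha e|\lesssim(\sigma_1+\varphi)^{1-\wt\alpha}$ in this plane for $\wt\alpha<1$. To leave the plane, integrate the bound $|\partial_\theta\partial^\alpha e|\lesssim\rho^{-\wt\alpha}$ in $\theta$.

(c) The derivative $\partial^\alpha(v^{p-1}e)$ is a linear combination of terms $v^{p-l}\prod_{i=1}^l\partial^{\alpha_i}g_i$, where $g_i\in\{v,e\}$ and $\sum\alpha_i=\alpha$. Suppose that $l'$ factors have $\wt{\alpha_i}>1$, and let $w$ be the total weight of the others. The term is bounded by a multiple of
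\[
d^{\,p-l'-w}\prod_{\wt{\alpha_i}>1}\big(1+\rho^{p-\wt{\alpha_i}}\big).
\]
If $p-l'-w\leqslant0$, replace $d$ by $\rho$ and bound each factor by $C\rho^{1-\wt{\alpha_i}}$. This gives $C\rho^{p-\wt\alpha}$. Otherwise the power of $d$ is bounded and $l'\leqslant1$, so the claim is immediate.
\end{proof}

Lemma \ref{L3}(b) and Lemma \ref{L4}(b) give $v_0=O_*(\varepsilon)$. Hence $f_0=O_p(\varepsilon^p)$ by Lemma \ref{L4}(c). If $f_j=O_p(A)$, then Lemma \ref{L3}(a) and Lemma \ref{L4}(a),(b) give $e_j=O_*(A)$. Finally,
\begin{equation}\label{diff}
f_{j+1}=\chi\,e_j\int_0^1F'(v_j+\xi e_j)\,\mathrm{d}\xi.
\end{equation}
By induction, for each fixed $j\geqslant0$ and large $\Lambda$,
\begin{equation}\label{loc}
f_j=O_p(\varepsilon^{p+j(p-1)}),\quad e_j=O_*(\varepsilon^{p+j(p-1)}),\quad v_j=O_*(\varepsilon),\quad v_j\simeq\varepsilon d\quad\text{on }\ml{D}_{\mathrm{loc}}.
\end{equation}

\subsection{Estimates for large time}
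Let $Z(z):=z_1+\varphi(z)$ for $z\in B_1$. We use the majorant
\[
W_l:=\varepsilon W^\bb+\varepsilon^pS_l,
\]
where
\[
W^\bb:=\mathrm{e}^tG_1*\mathbf{1}_{B_1},\qquad S_l:=\int_1^\infty\!\!\int_{B_1}\lambda^{l-p}\mathrm{e}^{\lambda(t-Z(z))}G_\lambda(x-z)\,\mathrm{d}z\,\mathrm{d}\lambda.
\]
By \eqref{Green}, $W^\bb\simeq\jt^{-m}$ on $\ml{K}\cap\{\theta\leqslant\theta_0\}$. The functions $S_l$ describe the emitted beam.

\begin{lemma}\label{L5}
\begin{enumerate}
\item[(a)] $S_l\lesssim t^{-3/2}\sigma_i^{-a-l}$ on $\ml{D}_i\cap\ml{K}\cap\{t\geqslant4\}$ for $i=1,2$.
\item[(b)] $S_0\gtrsim r^{-3/2}\sigma_1^{-a}$ if $\bar x=r\omega$ with $\omega\in\Omega$, $T_1/2\leqslant r\leqslant T_1$, $\sigma_1\leqslant r-t\leqslant2\sigma_1$ and $|y''|\leqslant\sigma_1^{\beta/4}$.
\item[(c)] $S_l\gtrsim\rho^{p-l+\beta/4}$ on $\ml{D}_{\mathrm{loc}}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\ell(z):=Z(z)+|x-z|-t$. If $\lambda|x-z|\geqslant1$, the integrand of $S_l$ is comparable to
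\begin{equation}\label{integrand}
\lambda^{l-p+m-1}|x-z|^{-m}\mathrm{e}^{-\lambda\ell(z)}.
\end{equation}

(a) Here $|x-z|\simeq t$ and $|x-z|\geqslant\omega\cdot(\bar x-\bar z)+c|y''-z''|^2/t$ for all $\omega\in\Omega$. By \eqref{tilt},
\[
\ell(z)\gtrsim\sigma_i+z_1^{8k}+|z'|^{2k}+|y''-z''|^2/t.
\]
Integration in $\lambda$, followed by scaling in $z$, gives
\[
S_l\lesssim t^{-m}\int_{B_1}\ell^{\,p-m-l}\,\mathrm{d}z\lesssim t^{-m+\frac{n-4}2}\,\sigma_i^{\,p-m-l+\frac\beta4+3\beta+\frac{n-4}2}=t^{-3/2}\sigma_i^{-a-l}.
\]
The scaled integral over $\R^n$ converges because $a>0$.

(b) Restrict to $\Lambda\leqslant\lambda\leqslant2\Lambda$, $|z_1|\leqslant\sigma_1^{\beta/4}$, $|z'|\leqslant\sigma_1^\beta$ and $|z''-y''|^2\leqslant\sigma_1r$. Then $\varphi(z)\lesssim\sigma_1$, since $\sigma_1r\leqslant\sigma_1^\beta$. The component of $\bar z$ orthogonal to $\omega$ is $O(\sigma_1^\beta)$, and $\sigma_1^{2\beta}\leqslant\sigma_1r$. Thus $|x-z|\leqslant r-\omega\cdot\bar z+C\sigma_1$, and \eqref{tilt} gives $\ell(z)\lesssim\sigma_1$. Now integrate \eqref{integrand}.

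(c) Since $S_l\gtrsim1$ on $\ml{D}_{\mathrm{loc}}$, we may assume that $\rho$ is small. Restrict to
\[
\rho^{-1}\leqslant\lambda\leqslant2\rho^{-1},\qquad\rho^{\beta/4}\leqslant\min\{x_1,0\}-z_1\leqslant2\rho^{\beta/4},\qquad|(z',z'')-y|^2\leqslant\rho(x_1-z_1).
\]
Then $|x-z|\simeq x_1-z_1\geqslant\rho$, $\varphi(z)\lesssim\rho$ and $\ell(z)\leqslant\varphi(z)-\theta+\rho\lesssim\rho$. The integral of $|x-z|^{-m}$ over these $z$ is $\simeq\rho^{m+\beta/4}$, and the claim follows from \eqref{integrand}.
\end{proof}

Fix $i\in\{1,2\}$. For $4\leqslant t\leqslant2T_i$ let $h(t)$ be the supremum of $W_0^{p-1}$ over the time slice of $\ml{D}_i\cap\ml{K}$. By Lemma \ref{L5}(a), \eqref{M} and $m(p-1)>1$,
\begin{equation}\label{h}
\|h\|_{L^1}\lesssim\varepsilon^{p-1}+(\varepsilon^p\sigma_i^{-a})^{p-1}T_i^{1-\mu}\lesssim\Lambda^{-c}.
\end{equation}
Indeed, the second term equals $\Lambda^{-\kappa(1-\mu)}\log\Lambda$ for $i=1$, and $\Lambda^{-\kappa a(p-1)}\log\Lambda$ for $i=2$. We take $c\leqslant(p-1)/8$ and write $\partial^{l,\alpha}:=\partial_t^l(\Lambda^{-1}\partial_x)^\alpha$.

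\begin{prop}\label{P1}
For each fixed $j\geqslant1$, all $l,\alpha$ and large $\Lambda$, we have on $\ml{D}_i\cap\ml{K}\cap\{t\geqslant4\}$
\[
v_j\simeq W_0,\qquad|\partial^{l,\alpha}v_j|\lesssim W_l,\qquad|\partial^{l,\alpha}f_j|\lesssim\Lambda^{-c(j-1)}hW_l,\qquad|\partial^{l,\alpha}e_j|\lesssim\Lambda^{-cj}W_l.
\]
\end{prop}
\begin{proof}
\emph{The first iterate.} For $l\geqslant n-1$ put
\[
g_l:=\mathbf{1}_{B_1}\int_1^\infty\lambda^{l-p-1}\mathrm{e}^{\lambda(t-Z(x))}\,\mathrm{d}\lambda,\qquad g^\bb:=\mathrm{e}^t\mathbf{1}_{B_1}+\jt^{-m(p-1)}W^\bb.
\]
By \eqref{P} and Lemma \ref{L1},
\[
\ml{P}*g_{l+n-1}=S_l\quad(l\geqslant0),\qquad\ml{P}*g^\bb\lesssim W^\bb.
\]
Near the origin in $\ml{D}_i$ we have $Z(x)-t\simeq d$, hence $g_l\simeq d^{p-l}$. There also
\[
\partial_t^lv_0^p=p(p-1)\cdots(p-l+1)(\partial_tv_0)^lv_0^{p-l}+O(\varepsilon^pd^{p-l+1}).
\]
The leading term is \emph{positive} and $\simeq\varepsilon^pd^{p-l}$, because $1<p<2$ and $\partial_tv_0<0$. The integral in $\ml{M}$ contributes only $O(\varepsilon^pd^{p-l+1})$. Away from the origin, all derivatives of $\ml{M}f_0$ are $O(\varepsilon^p\jt^{-mp})$ and supported in $\ml{K}$, while $g_l\lesssim\mathrm{e}^t\mathbf{1}_{B_1}$. Since $d\gtrsim\Lambda^{-1}$, we obtain
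\[
|\partial^{l,\alpha}\ml{M}f_0|\lesssim\varepsilon^p(g_l+g^\bb),\qquad\partial_t^{n-1}\ml{M}f_0\geqslant\varepsilon^p\big(C^{-1}g_{n-1}-Cg^\bb\big)
\]
in the entire backward cone of every point of $\ml{D}_i$. Convolution with $\ml{P}\geqslant0$ gives, for all $l\geqslant0$,
\[
|\partial^{l,\alpha}\ml{L}f_0|\lesssim\varepsilon^p(S_l+W^\bb),\qquad\ml{L}f_0\geqslant\varepsilon^p\big(C^{-1}S_0-CW^\bb\big).
\]
The coefficients of the $h_\alpha$ in $e_0$ are $O(\varepsilon^p)$, and $v_0\simeq\varepsilon W^\bb$ for $t\geqslant4$. This proves both claims on $v_1$.

\emph{The induction.} Assume the claims on $v_1,\dots,v_j$ and on $e_1,\dots,e_{j-1}$. The chain rule and \eqref{logc} bound $\partial^{l,\alpha}F(v_1)$ and $\partial^{l,\alpha}F(v_0)$ by $CW_0^{p-1}W_l$. This proves the claim on $f_j$ for $j=1$. For $j\geqslant2$, apply the same rules to \eqref{diff}.

For $t\leqslant4$ and $l\geqslant2$, we get from \eqref{wts}, \eqref{loc}, Lemma \ref{L5}(c) and \eqref{par} that
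\[
|\partial^{l,\alpha}f_j|\lesssim\varepsilon^{p+j(p-1)}\rho^{p-l}\lesssim\varepsilon^{j(p-1)}\Lambda^{\beta/4}W_l\leqslant\Lambda^{-cj}W_l.
\]
Lemma \ref{L1} and \eqref{h} now give $|\partial^{l,\alpha}\ml{L}f_j|\lesssim\Lambda^{-cj}W_l$. The coefficients of the $h_\alpha$ are $O(\varepsilon^{p+j(p-1)})$, so $e_j$ obeys the same bound. The claims on $v_{j+1}$ follow.
\end{proof}

\subsection{Existence of the exact solution}
We now regard $t=-t_0/2$ as the initial time. Let $\ml{D}$ be the past set of all points with $t\geqslant-t_0/2$, $\theta\leqslant\theta_0/2$ and $(t+\sigma_1/4,x)\in\ml{D}_1\cup\ml{D}_2$.

\begin{prop}\label{P2}
For large $\Lambda$ there are data in $\ml{C}_0^\infty(B_{2R+2})$, of size $O(\varepsilon)$ in every $\ml{C}^N$ norm, and a smooth solution $u$ in $\ml{D}$ with these data, such that $u_t\simeq W_0$ on $\ml{D}\cap\ml{K}\cap\{t\geqslant4\}$ and $u=u^\bb$ outside $\ml{K}$.
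\end{prop}
\begin{proof}
Let $J$ be a large integer. By \eqref{it}, $v_J=\partial_tu_J$, where $u_J$ is the sum of $u^\bb$, of free waves supported in $\ml{K}$, and of $\sum_{j<J}\Box^{-1}\ml{M}f_j$. Hence $u=u_J+w$ solves our equation for $t\geqslant-t_0/2$ provided that
\[
\Box w=\ml{M}\big[\mathbf{1}_{\{t\geqslant-t_0/2\}}\big(F(v_J+w_t)-F(v_J)+f_J\big)\big],\qquad w=w_t=0\ \text{ at }t=-t_0/2.
\]
By finite speed of propagation, $w$ is supported in $\ml{K}$. We may therefore cut off the nonlinear term smoothly between $\ml{K}$ and $\{|x|=t+3/4\}$. On the remaining set $v_J\gtrsim\Lambda^{-C}$. By \eqref{loc}, Proposition \ref{P1} and Lemma \ref{L5}(a), we also have there
\[
|\partial_x^\alpha v_J|\lesssim\Lambda^C,\qquad|\partial_x^\alpha f_J|\lesssim\Lambda^{C-cJ}\qquad(|\alpha|\leqslant n+1),
\]
with $C$ independent of $J$.

Fix $(t_1,x^1)\in\ml{D}$, and work in the backward cone of $(t_1+\sigma_1/4,x^1)$ up to time $t_1$. Its slices are balls with radii between $\sigma_1/4$ and $3T_2$, so their Sobolev constants are $O(\Lambda^C)$. Let $E_l(t)$ be the $L^2$ norm of $\nabla^l\nabla_{t,x}w$ on the slice. Let $\tilde h(t)$ be the supremum of $|v_J|^{p-1}$ on it; by \eqref{h}, $\|\tilde h\|_{L^1}\lesssim1$.

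Suppose that $E_l\leqslant\Lambda^{-L}$ for $l\leqslant n+1$, where $L$ is large but independent of $J$. Then $v_J+w_t\simeq v_J$, so the nonlinearity is smooth. Moreover, the spatial derivatives of $w_t$ of order at most $(n+1)/2$ are bounded. The energy inequality yields
\[
E_l(t)\lesssim\int_{-t_0/2}^t\Big(\tilde hE_l+\Lambda^C\sum_{l'<l}E_{l'}+\Lambda^{C-cJ}\Big)\mathrm{d}t'\qquad(l\leqslant n+1).
\]
Gronwall's lemma and induction on $l$ give $E_l\lesssim\Lambda^{C'-cJ}$, with $C'$ independent of $J$. We fix $J$ with $cJ>C'+L$. For large $\Lambda$ the assumed bound is improved, so the smooth solution continues up to time $t_1$. By uniqueness, the solutions in different cones agree. Finally, $u_t\simeq v_J\simeq W_0$ where claimed.

The data $u_J$, $v_J$ and, for \eqref{C}, $\partial_tv_J+f_J$ are defined on $\{t=-t_0/2,\ \theta\leqslant\theta_0\}\subset\ml{D}_0$. As $\rho\simeq1$ on $\ml{D}_0\cap\ml{K}$, Lemma \ref{L2}, \eqref{P} and \eqref{loc} show that all their derivatives are $O(\varepsilon)$. We multiply them by a fixed cut-off which equals $1$ for $\theta\leqslant\theta_0/2$ and vanishes near $\theta=\theta_0$.
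\end{proof}

\section{Blow-up of solutions}\label{S5}
\subsection{A localized test function argument}
\begin{prop}\label{P3}
For large $\Lambda$, the solution of Proposition \ref{P2} has no extension to $\{t>-t_0/2\}$ as a distributional solution with $u_t\in L^p_{\mathrm{loc}}$.
\end{prop}
\begin{proof}
Suppose that $u$ is such an extension, and let $v=u_t$. We adapt the test function method \cite{MP} to a thin layer. Write $\bar x=r\omega$, $\sigma=r-t$ and $V=r^{3/2}v$.

\emph{The test function.} Let $\zeta$ be smooth and nonincreasing, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. With an integer $N\geqslant2p/(p-1)$ put
\[
A:=\Big[\big(1-\zeta(r/T_1)\big)\,\zeta(r/T_2)\,\zeta(|\omega-e_1|/\vartheta)\,\zeta\big(|y''|/\sigma_1^{\beta/4}\big)\Big]^N.
\]
Let $H_0$ be smooth, zero on $(-\infty,1]$ and convex on $[1,2]$, with $H_0'>0$ on $(1,\infty)$ and $H_0'(\xi)=\xi^{-2}$ for $\xi\geqslant3$. Put $H(\sigma):=H_0(\sigma/\sigma_1)\zeta(\sigma/2\sigma_2)$. Then $\int|H'|\lesssim1$ and
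\begin{equation}\label{H}
0\leqslant H\lesssim\sigma_2^2\sigma_1^{-1}H'=\Lambda^{2\kappa-1}H'\qquad\text{for }\sigma\leqslant\sigma_2.
\end{equation}
The test function $\Psi:=r^{-3/2}AH$ satisfies $\Box\Psi=r^{-3/2}(-2A_rH'+\ml{E}H)$, where
\[
\ml{E}=-A_{rr}+\tfrac34r^{-2}A-r^{-2}\Delta_\omega A-\Delta_{y''}A.
\]
Since $(\vartheta T_1)^{-2}=\sigma_1^{-\beta/2}=\Lambda^{\beta/2}$, we have $|\ml{E}|\lesssim\Lambda^{\beta/2}A^{1/p}$. Note that
\begin{equation}\label{nodiff}
\Lambda^{2\kappa-1}\Lambda^{\beta/2}\leqslant T_2^{-1}.
\end{equation}
The support of $\Psi$ lies in $\ml{K}$, and $\theta\leqslant T_2\vartheta^2=o(1)$ on it. Its parts $\{r\leqslant T_1\}$ and $\{\sigma\geqslant\sigma_2\}$ lie in the interior of $\ml{D}$.

\emph{The identity.} We have $\Box u=F(v)-\gamma Q$, where $Q_t+\gamma Q=F(v)$ if $\gamma>0$. For the values of $x$ in question, the solution vanishes near the initial time. So $Q=\int_{-t_0/2}^t\mathrm{e}^{-\gamma(t-t')}F(v)\,\mathrm{d}t'$. Let $\langle\!\langle\cdot\rangle\!\rangle$ denote integration in $(r,\sigma)$ combined with averaging over $\omega\in\Omega$ and $|y''|\leqslant\sigma_1^{\beta/4}$. Testing $\Box v=\partial_t(F(v)-\gamma Q)$ against $\Psi$ gives
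\begin{equation}\label{id}
\langle\!\langle r^{-\mu}|V|^pAH'\rangle\!\rangle+2\langle\!\langle VA_rH'\rangle\!\rangle=\langle\!\langle V\ml{E}H\rangle\!\rangle+\gamma\langle\!\langle r^{3/2}QAH'\rangle\!\rangle.
\end{equation}
By \eqref{M},
\begin{equation}\label{crit}
T_2^{\frac32-\frac1{p-1}}=M(\log\Lambda)^{-\frac1{p-1}}=o(M).
\end{equation}

\emph{The part $\sigma\geqslant\sigma_2$.} Here, and at all earlier times at the same $x$, Proposition \ref{P2} and Lemmas \ref{L2} and \ref{L5}(a) give
\[
|V|\lesssim\varepsilon T_1^{3/2-m}+\varepsilon^p\sigma_2^{-a}\lesssim\big(\varepsilon\Lambda^{\kappa m}+\Lambda^{-\kappa a}\big)M\lesssim\Lambda^{-c}M=:M'.
\]
We used $m>1/(p-1)$, \eqref{crit} and $\kappa m\leqslant1/8$. Consequently $\gamma r^{3/2}Q\lesssim r^{-\mu}M'^p$. This part contributes to \eqref{id} at most a multiple of
\[
M'^pT_2^{1-\mu}+M'+M'\sigma_2\Lambda^{\beta/2}T_2=o(M).
\]

\emph{The part $\sigma\leqslant\sigma_2$.} Here $H'\geqslant0$. Let $X\in[0,\infty)$ be the contribution of this part to the first term of \eqref{id}.

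Since $Q\leqslant Q|_{\sigma=\sigma_2}+\int_\sigma^{\sigma_2}F(v)\,\mathrm{d}\sigma'$, Fubini's theorem and \eqref{H} bound the term containing $Q$ by $o(M)+o(1)X$.

For $r\leqslant T_1$ we have $V>0$ and $A_r\geqslant0$. By Proposition \ref{P2} and Lemma \ref{L5}(b), moreover, $V\gtrsim M$ if $\sigma\leqslant2\sigma_1$. This range therefore contributes at least $c_2M$ to $2\langle\!\langle VA_rH'\rangle\!\rangle$, where $c_2>0$ is independent of $\Lambda$.

For $r\geqslant T_1$ we have $|A_r|\lesssim T_2^{-1}A^{1/p}$. By \eqref{H} and \eqref{nodiff}, $|\ml{E}|H\lesssim T_2^{-1}A^{1/p}H'$ for all $r$. By Young's inequality and \eqref{crit}, the remaining terms are bounded by
\[
CT_2^{-1}\langle\!\langle|V|A^{1/p}H'\mathbf{1}_{\{\sigma\leqslant\sigma_2\}}\rangle\!\rangle\leqslant\frac X4+C\int_0^{T_2}r^{3/2}T_2^{-\frac p{p-1}}\,\mathrm{d}r=\frac X4+o(M).
\]
Altogether \eqref{id} yields $X/2+c_2M\leqslant o(M)$, which is impossible for large $\Lambda$.
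\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{T1}]
Shift the initial time to $0$. The set $\ml{D}$ is a union of backward cones with bases in $\{x_1\geqslant-1\}$, so a global solution would extend the solution of Proposition \ref{P2}. Since $\varepsilon\to0$ as $\Lambda\to\infty$, Propositions \ref{P2} and \ref{P3} prove the theorem for $R_0=2R+2$ and every $\gamma\geqslant0$.

The scaling $u\mapsto\lambda^{\frac{2-p}{p-1}}u(\lambda t,\lambda x)$ replaces $\gamma$ by $\lambda\gamma$ and $R_0$ by $R_0/\lambda$. As $R$ does not depend on $\gamma$, the general case follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Choose distinct points $x^j\in\mathbb{S}^{n-1}$ converging to a point different from all of them, and radii $0<r_j<\frac14\inf_{i\neq j}|x^i-x^j|^2$. The half-space $\{x\cdot x^j\geqslant1-r_j\}$ contains the ball $x^j+B_{r_j}$ and meets none of the other balls $x^i+B_{r_i}$.

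By Theorem \ref{T1} and a rigid motion, there are data $\mathbf{d}_j$ supported in $x^j+B_{r_j}$, with $\|\mathbf{d}_j\|_{\ml{C}^j}\leqslant2^{-j}\epsilon_j$, such that no data equal to $\mathbf{d}_j$ on this half-space admit a global solution. Then $\mathbf{d}:=\sum_j\epsilon_j^{-1}\mathbf{d}_j$ belongs to $\ml{C}_0^\infty$, and $\epsilon_j\mathbf{d}=\mathbf{d}_j$ on the $j$-th half-space.
\end{proof}

\section{Final remarks}
The following table records the behavior of small smooth data for \eqref{W} when $n\geqslant6$.

\begin{center}
\begin{tabular}{lll}
\toprule
Range of $p$ & Class of data & Behavior\\
\midrule
$1<p\leqslant\pG(n)$ & suitable sign conditions & blow-up \cite{Z}\\
$\pG(n)<p<1+\frac2{n-2}$ & all radial data & global existence \cite{HWY}\\
$\pG(n)<p<\frac32$ & data of Theorem \ref{T1} & blow-up\\
\bottomrule
\end{tabular}
\end{center}

\begin{remark}
The data are specially adjusted, and we make no claim about generic data. The mechanism also needs the limited smoothness of $|v|^p$ at $v=0$. It therefore does not apply to the quadratic model of \cite{CLPQ}.
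\end{remark}

\begin{remark}
We have not determined the true threshold, and our theorems do not cover $n=4,5$. The following consideration is only heuristic. On a flat front $|\theta|^p$ of unit width, the layer $|\theta|\simeq\sigma$ blows up in a time of order $\sigma^{-p(p-1)}$ and diffracts in a time of order $\sigma^{-1}$. This suggests that small data can blow up whenever $p<(1+\sqrt5)/2$. That value lies between $\pG(5)=3/2$ and $\pG(4)=5/3$, so we expect the Glassey conjecture to fail for $n=5$ as well.
\end{remark}

\end{document}
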